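\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\C}{\mathcal C}
\newcommand{\Pu}{\mathcal M^{+}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}

\title{Failure of partial regularity for fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J60, 35B65}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every dimension $n\geq5$ some uniformly elliptic equation $F(D^2u)=0$ has a $\C^{1,1}$ solution which is not $\C^2$ in any open set. In $\R^5$ every closed set is the singular set of a solution.
\end{abstract}

\section{introduction}

For fully nonlinear equations with no convexity, Armstrong, Silvestre and Smart \cite{ASS} obtained the following partial regularity theorem:

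\begin{theorem}\label{ass}
Let $F$ be uniformly elliptic and of class $\C^1$, with uniformly continuous derivative. Let $u$ be a viscosity solution of
\begin{equation}\label{eq}
F(D^2u)=0
\end{equation}
in a domain $\Omega\subset\R^n$. Then $u$ is locally $\C^{2,\alpha}$, for all $\alpha\in(0,1)$, outside a relatively closed set of Hausdorff dimension at most $n-\eps$. Here $\eps>0$ depends only on $n$ and the ellipticity constant.
\end{theorem}

We call a function $F$ on the space $\Sy_n$ of symmetric matrices uniformly elliptic with constant $\Lambda$ if
$$\tr N\leq F(M+N)-F(M)\leq\Lambda\tr N\qquad\text{whenever } N\geq0.$$

There are no singular points if $n=2$ (\cite{Ni}), or if $F$ is convex or concave (\cite{Ev,Kr}). That they can occur in general was discovered by Nadirashvili and Vl\u adu\c t in dimension twelve \cite{NV1}. The smallest known example is built from the Cartan cubic
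\begin{equation}\label{cartan}
P(x)=\sqrt6\,\tr x^3,\qquad x\in\R^5\simeq\{x\in\Sy_3:\tr x=0\},\quad |x|^2=\tr x^2 .
\end{equation}
It is due to Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV}:

\begin{theorem}\label{ntv}
The function $P(x)/|x|$ is a viscosity solution in $\R^5$ of a uniformly elliptic equation of the form \eqref{eq}.
\end{theorem}

\begin{remark}
The same holds for $P(x)/|x|^{\delta}$ with $1<\delta<2$, see \cite{NV2}. These solutions are singular at one point. Adding variables gives singular sets of codimension five.
\end{remark}

Ellipticity by itself only makes $F$ Lipschitz continuous, and the Isaacs operators of stochastic games are in general no better than that. The $\C^1$ hypothesis enters Theorem \ref{ass} through Savin's theorem on small solutions \cite{Sa}, which turns flatness at one point into regularity in a neighbourhood. Whether Theorem \ref{ass} remains true without this hypothesis is recorded as an open problem by Fern\'andez-Real and Ros-Oton \cite[Chapter 4]{FRRO}.

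We show here that it does not, and that the singular set is subject to no restriction at all. Let us say that $u$ is {\it $\C^{2,\gamma}$ at the point $x$} if $u(y)=q(y)+O(|y-x|^{2+\gamma})$ as $y\to x$, for some polynomial $q$ of degree at most two. Our main result is the following:

\begin{theorem}\label{main}
Let $K$ be a closed subset of $\R^5$. There are a uniformly elliptic $F$, with $\Lambda=50$ and $F(0)=0$, and a viscosity solution $u\in\C^{1,1}_{\rm loc}(\R^5)\cap\C^\infty(\R^5\setminus K)$ of \eqref{eq}, for which either one of the following properties may be prescribed:
\begin{itemize}
\item[(a)] at the points of a dense subset of $K$ the function $u$ is not twice differentiable;
\item[(b)] $u\in\C^2(\R^5)$, but at the points of a dense subset of $K$ it is not $\C^{2,\gamma}$ for any $\gamma>0$.
\end{itemize}
In particular, for every $n\geq5$ some uniformly elliptic equation \eqref{eq} has a solution in $\C^{1,1}_{\rm loc}(\R^n)$ which is not of class $\C^2$ in any nonempty open set.
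\end{theorem}

\begin{remark}\label{hom}
For $n\geq7$ the last assertion holds in the unit ball with an operator $F$ that is positively homogeneous of degree one. This is proved after the main result.
\end{remark}

What is lost is the closedness of the exceptional set. The bound on its dimension survives in a pointwise form, for every $F$ and with a H\"older right hand side:

\begin{theorem}\label{point}
Let $F$ be uniformly elliptic, let $0<\gamma<\alpha\leq1$, and let $u$ be a viscosity solution of $F(D^2u)=f$ in $\Omega\subset\R^n$ with $f\in\C^{0,\alpha}(\Omega)$. Then $u$ is $\C^{2,\gamma}$ at every point outside a set of Hausdorff dimension at most $n-\eps_0(\alpha-\gamma)$, where $\eps_0=\eps_0(n,\Lambda)>0$.
\end{theorem}

For $f=0$ this follows quickly from the $W^{3,\eps}$ estimate in \cite{ASS}, whose derivation we reuse. Our results do not decide the case $n=3,4$, nor the optimal dimension in Theorem \ref{ass} when $F\in\C^1$. For convex operators without differentiability, solutions with non-Lipschitz Hessian were recently found by Fern\'andez-Real \cite{FR}. These are of course classical.

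Nowhere regular solutions of elliptic {\it systems} are known from the work of M\"uller and \v Sver\'ak \cite{MS}. They are produced by convex integration. That method relies on rank one connections, and a level set of a uniformly elliptic $F$ has none.

Our construction resembles instead the scheme by which Dinew, Zhang and Zhang \cite{DZZ} passed from $\C^{1,1}$ to $\C^{2,\alpha}$ for the complex Monge-Amp\`ere equation. It goes back to Wang \cite{Wa}, Caffarelli \cite{Caf} and Campanato \cite{Cam}. In \cite{DZZ} one attaches to each point a chain of solutions of frozen problems on shrinking balls. A symmetry group gives estimates for them that do not depend on the scale (\cite{BT}). The Hessians at two points are then compared through the member of the chain which belongs to the scale of these points.

Theorem \ref{point} uses a chain of approximating solutions in this usual way. For Theorem \ref{main} we {\it prescribe} a chain of models and build $u$ from it. At a given point we freeze $u$ to its Taylor polynomial. On smaller and smaller balls we pass slowly from that polynomial to $P$, and then from $P$ to $P/|x|$. Our scale invariant estimate comes from the symmetry of $P$. Since any two points are compared with a single member of the chain, the errors do not add up along it, and the operation can be repeated infinitely often with bounded ellipticity.

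The criterion for a function to solve some equation is taken from \cite{NV1}, and the idea of comparing ordered eigenvalues from \cite{NTV,NV2}. We need the exponents $0\leq\delta\leq1$ together with a lower bound for differences of Hessians, so we give this computation in full. Theorem \ref{ntv} is not used.

\section{preliminaries}

We write $\|N\|$ for the operator norm of $N\in\Sy_n$ and $\lambda_1(N)\geq\dots\geq\lambda_n(N)$ for its eigenvalues. Weyl's inequality states that
\begin{equation}\label{weyl}
\lambda_1(M-M')\geq\lambda_i(M)-\lambda_i(M'),\qquad i=1,\dots,n.
\end{equation}
Put $h(N):=\min\{\lambda_1(N),-\lambda_n(N)\}$. For $\kappa\in(0,1]$ we call $N$ {\it $\kappa$-hyperbolic} if $h(N)\geq\kappa\|N\|$. The function $h$ is $1$-Lipschitz, so for $\kappa$-hyperbolic $N$ and $0<\eps<\kappa/2$ we have
\begin{equation}\label{stab}
\|E\|\leq\eps\|N\|\ \Longrightarrow\ N+E\text{ is $(\kappa-2\eps)$-hyperbolic and }\|N+E\|\geq\tfrac12\|N\|.
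\end{equation}
Let $\Pu(N):=\Lambda\tr N^+-\tr N^-$ be the Pucci operator. It is subadditive and uniformly elliptic with constant $\Lambda$. The following is a form of the criterion from \cite{NV1}:

\begin{theorem}[Existence of the operator]\label{crit}
Let $\mathcal H\subset\Sy_n$ be nonempty. Suppose that all differences of its elements are $\kappa$-hyperbolic and have rank at most $m$, where $m\geq2$. Put $\Lambda=(m-1)/\kappa$. Then
$$F(M):=\inf_{H\in\mathcal H}\Pu(M-H)$$
is uniformly elliptic with constant $\Lambda$ and vanishes on $\mathcal H$. Any $u\in\C^{1,1}_{\rm loc}$ with $D^2u\in\mathcal H$ almost everywhere is a viscosity solution of \eqref{eq}.
\end{theorem}

Indeed, if $N$ is one of the differences, then $\tr N^+\geq\kappa\|N\|$ and $\tr N^-\leq(m-1)\|N\|$, so $\Pu(N)\geq0$. Hence $F=0$ on $\mathcal H$. For fixed $H_0\in\mathcal H$, subadditivity gives $F(M)\geq-\Pu(H_0-M)>-\infty$, and ellipticity passes to the infimum. The last assertion is the standard consequence of Bony's maximum principle (\cite{Bo,Lio}).

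The next two results are needed only for Theorem \ref{point}. Let $S(A)$ be the class of continuous $v$ such that both $w=v$ and $w=-v$ satisfy $\Pu(D^2w)\geq-A$ in the viscosity sense. It is closed under locally uniform limits. In both statements $C$ depends only on $n$ and $\Lambda$.

\begin{theorem}[\cite{CC,CIL} Basic estimates]\label{basic}
Let $F$ be uniformly elliptic, $g\in\C(\bar B_1)$ and $\phi\in\C(\partial B_1)$. The problem $F(D^2v)=g$ in $B_1$, $v=\phi$ on $\partial B_1$ has a unique viscosity solution. It belongs to $\C^1(B_1)$ and
$$\sup_{B_{3/4}}|\nabla v|\leq C(\sup|\phi|+\sup|g|+|F(0)|).$$
The difference of two solutions with continuous right hand sides $g,g'$ belongs to $S(\sup|g-g'|)$. If $v\in\C(\bar B_1)$ belongs to $S(A)$ and vanishes on $\partial B_1$, then $|v|\leq CA$.
\end{theorem}

\begin{theorem}[\cite{Lin}, {\cite[Chapter 7]{CC}} $W^{2,\eps}$ estimate]\label{lin}
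There is $\eps_0=\eps_0(n,\Lambda)>0$ with the following property. Let $v\in S(A)$ and $|v|\leq A$ in $B_{3/4}$, and let $t\geq1$. Then for every $x\in B_{1/2}$ outside a set of measure at most $Ct^{-\eps_0}$ there is an affine function $\ell$ with
$$|v(y)-\ell(y)|\leq At|y-x|^2\qquad\text{for all }y\in B_{3/4}.$$
\end{theorem}

Finally we list the classical properties of the cubic \eqref{cartan}. It is invariant under orthogonal conjugation. Every $x$ is conjugate to a diagonal matrix with entries
$$\sqrt{2/3}\;r\cos(\theta+2\pi k/3),\qquad k=0,1,2,\quad r=|x|,\quad 0\leq\theta\leq\pi/3.$$
On the plane of diagonal matrices $P=r^3\cos3\theta$, with $(r,\theta)$ polar coordinates. We have $D^2P(x)[\xi,\xi]=6\sqrt6\,\tr(x\xi^2)$. Thus at a diagonal point this plane contains $\nabla P$ and is invariant under $D^2P$, with eigenvalues $\pm6r$. The three off-diagonal directions are eigenvectors with eigenvalues $-6r\cos(\theta+2\pi k/3)$. It follows that
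\begin{equation}\label{ident}
\Delta P=0,\quad |P|\leq|x|^3,\quad|\nabla P|^2=9|x|^4,\quad\|D^2P\|=6|x|,\quad\sum_{i,j}P_{ij}^2=126|x|^2 .
\end{equation}

\section{proof of main result}

\noindent{\bf proof of Theorem \ref{main}:}
\smallskip

{\it Step 1. The homogeneous models.} For $\delta\in[0,1]$ and $|a|=1$ let $M_\delta(a)$ be the Hessian of $P(x)/|x|^\delta$ at $a$, that is
\begin{equation}\label{M}
M_\delta(a)=D^2P-\delta(\nabla P\otimes a+a\otimes\nabla P)+\delta(\delta+2)P\,a\otimes a-\delta P\,I,
\end{equation}
with $P$ and its derivatives evaluated at $a$. Extend it to $\R^5$ by $M_\delta(ra):=rM_\delta(a)$ for $r\geq0$. This is an odd function, and $M_0=D^2P$. We claim that for all $z,z'\in\R^5$ the matrix $N:=M_\delta(z)-M_\delta(z')$ satisfies
\begin{equation}\label{model}
h(N)\geq\tfrac1{12}\|N\|,\qquad\|N\|\geq c_1|z-z'|,
\end{equation}
where $c_1>0$ is an absolute constant.

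Put $d=3-\delta\in[2,3]$. For a unit vector $a$ let $p=P(a)=\cos3\theta$ and $t=\cos(\theta+\pi/3)$. Then $|t|\leq1/2$, and $p=3t-4t^3$ is an increasing function of $t$. By \eqref{M} the off-diagonal directions give the eigenvalues
$$e_1=6\cos(\pi/3-\theta)-\delta p\ \geq\ e_2=6t-\delta p\ \geq\ e_3=-6\cos\theta-\delta p$$
of $M_\delta(a)$. The remaining two eigenvalues $f_\pm$ are those of the planar Hessian of $r^d\cos3\theta$, which in the polar frame is
$$\begin{pmatrix}d(d-1)p&-3(d-1)\sin3\theta\\-3(d-1)\sin3\theta&(d-9)p\end{pmatrix}.$$
Its determinant is negative, so $f_-<0<f_+$. Adding the five eigenvalues we get
\begin{equation}\label{trace}
\tr M_\delta(a)=-\delta(9-\delta)p .
\end{equation}
With $A=d^2-2d+9$ and $B=6(d-1)$ we have
$$2f_+=(d^2-9)p+\sqrt{B^2+(A^2-B^2)p^2},\qquad A^2-B^2=(9-d^2)(5-d)(d+1)\geq0 .$$
This is a convex function of $p$. Its derivative at $p=1$ equals
$$-2(9-d^2)(d-1)(d-2)/A\leq0.$$
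Hence $f_+$ is nonincreasing in $p\in[-1,1]$, and $f_+\geq f_+|_{p=1}=d(d-1)\geq d$.

Suppose that $p\geq0$. Then $e_2=p\,g(p)$, where $g(p):=6/(3-4t^2)-\delta$ is nondecreasing on $[0,1]$ with values in $[1,d]$. In particular $f_-<e_2\leq f_+$, so $e_2$ is the middle one of the five eigenvalues. Also $e_1$ decreases as $p$ increases. We conclude that for $0\leq p\leq1$
\begin{equation}\label{eig}
\lambda_3(M_\delta(a))=p\,g(p),\qquad\lambda_1(M_\delta(a))=T(p),
\end{equation}
where $g\geq1$ is nondecreasing and $T:=\max\{e_1,f_+\}\geq2$ is nonincreasing. By oddness $\lambda_3(M_\delta(a))=p\,g(|p|)$ for negative $p$ as well.

In proving \eqref{model} we may assume, by continuity, that $z,z'\neq0$. Let $p,p'$ be the values of $P$ at $z/|z|$ and $z'/|z'|$, and put $\Pi=|z|p$, $\Pi'=|z'|p'$. Interchanging $z$ and $z'$ if necessary, we assume that $D:=\Pi-\Pi'\geq0$. By \eqref{trace},
$$-8D\leq\tr N\leq0 .$$
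Let us show that $\lambda_1(N)\geq D$. If $D=0$ this follows from $\tr N=0$. For $D>0$ we use \eqref{weyl} and \eqref{eig}, and there are two cases.

{\it Case 1.} $p\geq0\geq p'$. Then $\lambda_1(N)\geq\Pi g(p)-\Pi'g(|p'|)\geq D$.

{\it Case 2.} $pp'>0$. Replacing $(z,z')$ by $(-z',-z)$ changes neither $N$ nor $D$, so we may take $p,p'>0$. If $p\geq p'$, then
$$\lambda_1(N)\geq\Pi g(p)-\Pi'g(p')\geq Dg(p')\geq D.$$
If $p<p'$, then
$$\lambda_1(N)\geq\Pi\,\frac{T(p)}p-\Pi'\,\frac{T(p')}{p'}\geq D\,\frac{T(p')}{p'}\geq D .$$

It follows that
$$-\lambda_5(N)\leq4\lambda_1(N)-\tr N\leq12\lambda_1(N),\qquad\lambda_1(N)\leq\tr N-4\lambda_5(N)\leq-4\lambda_5(N),$$
which is the first inequality in \eqref{model}.

For the second one define a linear map $L:\Sy_5\to\R^5$ by $L(N)_k=\sum_{i,j}P_{ijk}N_{ij}$. Differentiating the identities \eqref{ident} and using Euler's relation, we find at a unit vector $a$
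$$L(I)=0,\quad L(D^2P)=126a,\quad L(\nabla P\otimes a+a\otimes\nabla P)=36a,\quad L(a\otimes a)=2\nabla P.$$
Therefore
$$L(M_\delta(z))=(126-36\delta)z+2\delta(\delta+2)Y(z),\qquad Y(z):=P(z)\nabla P(z)/|z|^4 .$$
The field $Y$ is Lipschitz and homogeneous of degree one. At a unit vector $a$,
\begin{align*}
(DY\,\xi)\cdot\xi&=(\nabla P\cdot\xi)^2-4P\,(\nabla P\cdot\xi)(a\cdot\xi)+P\,D^2P[\xi,\xi]\\
&\geq-4P^2(a\cdot\xi)^2-6|\xi|^2\geq-10|\xi|^2 .
\end{align*}
Thus $L(N)\cdot(z-z')\geq(90-60)|z-z'|^2$, and \eqref{model} is proved.
\smallskip

{\it Step 2. Admissible functions.} By a {\it cubic} we mean a homogeneous polynomial of degree three. We call $u\in\C^{1,1}_{\rm loc}(\R^5)$ {\it $\kappa$-admissible} if it equals a cubic outside a compact set, is smooth outside a finite set $\Sigma(u)$, and
\begin{itemize}
\item[(A1)] $D^2u(x)-D^2u(y)$ is $\kappa$-hyperbolic for all $x,y\notin\Sigma(u)$;
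\item[(A2)] for each $x\notin\Sigma(u)$ there is $c>0$ such that $\|D^2u(x)-D^2u(y)\|\geq c|x-y|$ for all $y\notin\Sigma(u)$.
\end{itemize}
A cubic $Q$ is $\kappa$-admissible exactly when $D^2Q(\xi)$ is nonzero and $\kappa$-hyperbolic for every $\xi\neq0$. By \eqref{model}, $P$ is $\frac1{12}$-admissible.

Let $u$ be $\kappa$-admissible and $x_0\notin\Sigma(u)$. Denote by $Q_{x_0}$ the cubic term in the Taylor expansion of $u$ at $x_0$. Then $D^2Q_{x_0}(\xi)$ is the derivative of $D^2u$ at $x_0$ in the direction $\xi$, so (A1) and (A2) show that
\begin{equation}\label{taylor}
Q_{x_0}\text{ is $\kappa$-admissible.}
\end{equation}
Moreover (A2) is locally uniform: there are $r_0,c_2>0$, depending on $u$ and $x_0$, such that
\begin{equation}\label{unif}
\|D^2u(x)-D^2u(y)\|\geq c_2|x-y|\qquad\text{for }x\in B(x_0,r_0),\ y\notin\Sigma(u).
\end{equation}
Indeed, $D^2u$ is an immersion at $x_0$, so such a bound holds when both points lie in some ball $B(x_0,r_1)$. For $y$ outside this ball it follows from (A2) at $x_0$ and the continuity of $D^2u$ at $x_0$, provided that $r_0$ is much smaller than $r_1$.
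\smallskip

{\it Step 3. One singular point.} Fix $\kappa_0\in(\frac2{25},\frac1{12})$. We construct a $\kappa_0$-admissible function $W$ with $\Sigma(W)=\{0\}$ which equals $P$ outside $B_1$.

Choose a smooth $\psi:\R\to(0,1]$ with $\psi=1$ on $[0,\infty)$, such that for $\sigma\leq-2$
$$\psi(\sigma)=e^{\sigma}\ \text{ in case (a)},\qquad\psi(\sigma)=1/|\sigma|\ \text{ in case (b)}.$$
In both cases $|\psi'|+|\psi''|\leq C\psi$. In this step $C$ depends only on $\psi$. For a small $\eta\in(0,1)$ put
$$\beta(s)=\psi(\eta s),\qquad b(s)=\exp\int_0^s\beta,\qquad W(x)=b(\log|x|)\,\frac{P(x)}{|x|}.$$
Then $W=P$ for $|x|\geq1$. The function $b$ is strictly increasing, $b'=b\beta$, and
\begin{equation}\label{slow}
|\beta'|+|\beta''|\leq C\eta\beta .
\end{equation}
Write $x=e^sa$ with $|a|=1$, and set $Z(x)=b(s)a$. Differentiating twice and comparing with \eqref{M}, we obtain
\begin{equation}\label{hessW}
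D^2W(x)=M_{1-\beta(s)}(Z(x))+E(x),\qquad E(x)=b(s)\beta'(s)P(a)\,a\otimes a .
\end{equation}
Near the origin $W=O(|x|^2)$, $\nabla W=O(|x|)$ and $D^2W$ is bounded. Hence $W\in\C^{1,1}_{\rm loc}$.

Take two points $x_i=e^{s_i}a_i$ with $s_1\geq s_2$, and let $b_i,\beta_i,Z_i$ be the corresponding values. Note that
$$|Z_1-Z_2|^2=(b_1-b_2)^2+b_1b_2|a_1-a_2|^2 .$$
We compare both Hessians with the model that belongs to the scale of $x_1$. By \eqref{M} and \eqref{slow},
$$\|M_{1-\beta_1}(Z_2)-M_{1-\beta_2}(Z_2)\|\leq Cb_2|\beta_1-\beta_2|\leq C\eta\,b_2\log\frac{b_1}{b_2}\leq C\eta(b_1-b_2).$$
By \eqref{slow} we also have $|b\beta'|\leq C\eta b$ and $|(b\beta')'|\leq C\eta b'$, so that
$$\|E(x_1)-E(x_2)\|\leq C\eta\big(b_1-b_2+b_2|a_1-a_2|\big).$$
Altogether
$$\big\|D^2W(x_1)-D^2W(x_2)-\big(M_{1-\beta_1}(Z_1)-M_{1-\beta_1}(Z_2)\big)\big\|\leq C\eta|Z_1-Z_2| .$$
We now fix $\eta$ small. Then \eqref{model} and \eqref{stab} give (A1) with the constant $\kappa_0$, together with
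$$\|D^2W(x_1)-D^2W(x_2)\|\geq\tfrac12c_1|Z_1-Z_2|.$$
The map $Z$ is a diffeomorphism of $\R^5\setminus\{0\}$ onto $\{|z|>b(-\infty)\}$, and it is the identity outside $B_1$. For fixed $x\neq0$ the ratio $|Z(x)-Z(y)|/|x-y|$ therefore stays away from zero as $y\to x$, as $y\to0$ and as $y\to\infty$. This proves (A2).

In case (a) the function $\beta$ is integrable at $-\infty$. So $b(-\infty)>0$ and
\begin{equation}\label{casea}
W(x)=b(-\infty)\,P(x)/|x|+o(|x|^2)\qquad\text{as }x\to0 .
\end{equation}
In case (b) we have, for some $c_3>0$,
\begin{equation}\label{caseb}
W(x)=c_3\,\big|\log|x|\big|^{-1/\eta}\,P(x)/|x|\qquad\text{near }0 .
\end{equation}
In this case $D^2W(x)\to0$ as $x\to0$ by \eqref{hessW}, so $W\in\C^2(\R^5)$.
\smallskip

{\it Step 4. Changing the cubic.} Let $Q^\tau$, $\tau\in\R$, be a smooth family of $\kappa$-admissible cubics which is constant for $\tau\leq-1$ and for $\tau\geq0$. Let $0<\eps<\kappa$. We claim that for small $\eta$ the function
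$$V(x):=Q^{\tau(x)}(x),\qquad\tau(x):=\eta\log|x|,$$
is $(\kappa-\eps)$-admissible. It is smooth, equals $Q^0$ outside $B_1$, and equals $Q^{-1}$ near the origin.

Here the constants depend only on the family. By compactness $\|D^2Q^\tau(\xi)\|\geq c_4|\xi|$ for all $\tau$ and $\xi$. For $j=1,2,3$, the derivatives of order $j$ in $x$ of the coefficients of $Q^{\tau(x)}$ are bounded by $C\eta|x|^{-j}$. Hence
$$D^2V(x)=(D^2Q^{\tau(x)})(x)+E(x),$$
where $E$ has Lipschitz constant at most $C\eta$. For $0<|y|\leq|x|$ it follows that
\begin{align*}
\big\|D^2V(x)-D^2V(y)-(D^2Q^{\tau(x)})(x-y)\big\|&\leq C\eta\,|y|\log\frac{|x|}{|y|}+C\eta|x-y|\\
&\leq C\eta|x-y| .
\end{align*}
By continuity this also holds for $y=0$. Now \eqref{stab} gives (A1) and (A2).
\smallskip

{\it Step 5. Freezing and gluing.} Let $u$ be $\kappa$-admissible and $0<\eps<\kappa$. We describe two modifications of $u$ near a point $x_0\notin\Sigma(u)$. To simplify the notation we translate the variable so that $x_0=0$.

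First let $T_3$ be the Taylor polynomial of $u$ of order three at $0$, and let $\chi\in\C_0^\infty(B_1)$ be equal to $1$ on $B_{1/2}$. For small $r<r_0$ put
$$\varphi(x):=\chi(x/r)\,(T_3-u)(x).$$
Then $|D^j\varphi|\leq Cr^{4-j}$ for $j\leq3$, with $C$ independent of $r$. If one of the points $x,y\notin\Sigma(u)$ lies in $B_r$, then \eqref{unif} gives
$$\|D^2\varphi(x)-D^2\varphi(y)\|\leq Cr|x-y|\leq\frac{Cr}{c_2}\,\|D^2u(x)-D^2u(y)\| .$$
For all other pairs the left side is zero. By \eqref{stab}, for small $r$ the function $u+\varphi$ is $(\kappa-\eps)$-admissible, and it equals $T_3$ near $0$.

Second, suppose that $u=q+Q$ in a ball $B_r$ disjoint from $\Sigma(u)$, where $\deg q\leq2$ and $Q$ is a cubic. Let $U$ be a $\kappa$-admissible function which equals $Q$ outside a ball $B_R\supset\Sigma(U)$. Put
$$\tilde u(x):=u(x)+\rho^3(U-Q)(x/\rho),\qquad\rho R<\min\{r/2,r_0\}.$$
Then $\tilde u=q+\rho^3U(\cdot/\rho)$ in $B_r$. The difference $\tilde u-u$ vanishes outside $B_{\rho R}$, and its $\C^{1,1}$ norm is $O(\rho)$. We claim that for small $\rho$ the function $\tilde u$ is $(\kappa-\eps)$-admissible, with $\Sigma(\tilde u)=\Sigma(u)\cup\rho\,\Sigma(U)$. Let $x,y$ lie outside this set.

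{\it Case 1.} Both points lie in $B_r$. Then
$$D^2\tilde u(x)-D^2\tilde u(y)=\rho\big(D^2U(x/\rho)-D^2U(y/\rho)\big).$$

{\it Case 2.} Both points lie outside $B_{\rho R}$. Then the difference of the Hessians is the same as for $u$.

{\it Case 3.} One point lies in $B_{\rho R}$ and the other outside $B_r$. By \eqref{unif},
$$\|D^2u(x)-D^2u(y)\|\geq c_2|x-y|\geq c_2r/2,$$
while passing from $u$ to $\tilde u$ changes this matrix by $O(\rho)$. Thus \eqref{stab} applies.

These cases cover all pairs, and in each of them (A1) holds with the constant $\kappa-\eps$. For fixed $x$ each case also gives a lower bound of the form $c|x-y|$: the first by (A2) for $U$, the second by (A2) for $u$, and the third with $c=c_2/2$. This proves the claim.
\smallskip

{\it Step 6. Inserting a singular point.} Let $u$ be $\kappa$-admissible with $\kappa\leq\kappa_0$, and suppose that $u=P$ outside a compact set. Let $x_0\notin\Sigma(u)$ and $0<\eps<\kappa$. We show that there is a function $\varphi$, supported in $B(x_0,\eps)$ and with $\|\varphi\|_{\C^{1,1}}\leq\eps$, such that $u+\varphi$ is $(\kappa-\eps)$-admissible, $\Sigma(u+\varphi)=\Sigma(u)\cup\{x_0\}$, and
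\begin{equation}\label{local}
(u+\varphi)(x_0+\xi)=q(\xi)+\rho^3W(\xi/\rho)\qquad\text{for small }|\xi|,
\end{equation}
with some $\rho>0$ and some polynomial $q$ of degree at most two.

We need to join $Q_{x_0}$ to $P$ through cubics which are as hyperbolic as $u$ is, and $u$ itself provides such a path. The set $\R^5\setminus\Sigma(u)$ is connected. Choose in it a smooth curve $\Gamma(\tau)$, equal to $x_0$ for $\tau\geq0$, and equal for $\tau\leq-1$ to a point near which $u=P$. By \eqref{taylor} the cubics $Q^\tau:=Q_{\Gamma(\tau)}$ are $\kappa$-admissible, and $Q^0=Q_{x_0}$, $Q^{-1}=P$. Step 4 gives a smooth $(\kappa-\eps/4)$-admissible function $V$ which equals $Q_{x_0}$ outside $B_1$ and $P$ near the origin.

Now we apply Step 5 three times, each time with $\eps/4$ in place of $\eps$. The first modification makes the function equal to $q(\xi)+Q_{x_0}(\xi)$ for small $\xi=x-x_0$. The second modification, with $U=V$, makes it equal to $q(\xi)+P(\xi)$ on a smaller ball. The second modification once more, with $U=W$, gives \eqref{local}. The three changes have arbitrarily small supports and $\C^{1,1}$ norms, so their sum $\varphi$ has the required properties. In case (b) it is of class $\C^2$.
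\smallskip

{\it Step 7. Passing to the limit.} Let $x_1,x_2,\dots$ be a finite or infinite sequence of distinct points of $K$ which is dense in $K$. Fix numbers $\kappa_0>\kappa_1>\dots>2/25$ and put $u_0=P$. By Step 6 we construct inductively $\kappa_k$-admissible functions $u_k=u_{k-1}+\varphi_k$ with $\Sigma(u_k)=\{x_1,\dots,x_k\}$, such that
$$\operatorname{supp}\varphi_k\subset B(x_k,2^{-k}),\qquad\|\varphi_k\|_{\C^{1,1}}\leq2^{-k},$$
and
\begin{equation}\label{persist}
|\varphi_k(x)|\leq2^{-k}|x-x_j|^3\qquad\text{for all }x\in\R^5\text{ and }j<k .
\end{equation}
The last condition holds as soon as $\eps$ in Step 6 is small enough in terms of the distances $|x_k-x_j|$. Define
$$u:=P+\sum_k\varphi_k\in\C^{1,1}_{\rm loc}(\R^5).$$
In case (b) the series converges in $\C^2$. A point outside $K$ has a neighbourhood which meets only finitely many of the supports, so $u$ is smooth outside $K$.

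For $x\notin\{x_1,x_2,\dots\}$ the limit $H(x):=\lim_kD^2u_k(x)$ exists, and $H=D^2u$ almost everywhere. By (A1) all differences $H(x)-H(y)$ are $\frac2{25}$-hyperbolic. We apply Theorem \ref{crit} to the set of values of $H$, with $m=5$. It gives an operator $F$ with $\Lambda=50$ for which $u$ is a viscosity solution of \eqref{eq}. If we first subtract from $u$ a quadratic form whose Hessian is one of the values of $H$, then also $F(0)=0$.

By \eqref{local} and \eqref{persist}, for every $j$ there are $\rho_j>0$ and a polynomial $q_j$ of degree at most two such that
$$u(x_j+\xi)=q_j(\xi)+\rho_j^3\,W(\xi/\rho_j)+O(|\xi|^3)\qquad\text{as }\xi\to0 .$$
The function $P(\xi)/|\xi|$ is odd and nonzero, so it is not a quadratic form. In case (a) it follows from \eqref{casea} that $u$ is not twice differentiable at $x_j$. In case (b), \eqref{caseb} shows that $q_j$ is the second order Taylor polynomial of $u$ at $x_j$, and that the remainder is not $O(|\xi|^{2+\gamma})$ for any $\gamma>0$.

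For the last assertion take $K=\R^5$ in case (a), and regard $u$ as a function on $\R^n$ which depends on the first five variables only. The differences of its Hessians are still $\frac2{25}$-hyperbolic and of rank at most five, so Theorem \ref{crit} applies again. \qed
\medskip

\noindent{\bf proof of Remark \ref{hom}:}
\smallskip

Let $u$ and $H$ be as above, with $K=\R^5$ in case (a). Put $\kappa=2/25$, and let $c_5>0$ be a bound for $\|H\|$ in $B_1$. Consider
$$\hat u(x,y):=u(x)+\tfrac12c_5(y_1^2-y_2^2),\qquad(x,y)\in\R^5\times\R^{n-5},$$
and let $\mathcal H$ be the cone of all matrices $\mu\operatorname{diag}(H(x),c_5,-c_5,0,\dots,0)$ with $\mu\geq0$, $x\in B_1$. Let $N$ be the difference of two of them, corresponding to $(\mu,x)$ and $(\mu',x')$ with $\mu\geq\mu'$. Looking at the two blocks separately, we find
$$h(N)\geq c_5(\mu-\mu'),\qquad h(N)\geq\kappa\mu'\|H(x)-H(x')\|-c_5(\mu-\mu').$$
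Therefore
$$\|N\|\leq\mu'\|H(x)-H(x')\|+c_5(\mu-\mu')\leq(2/\kappa+1)\,h(N).$$
Theorem \ref{crit} gives an equation for $\hat u$ in the unit ball. Its operator is positively homogeneous because $\mathcal H$ is a cone. \qed
\medskip

\noindent{\bf proof of Theorem \ref{point}:}
\smallskip

By covering and rescaling we may assume that $\bar B_2\subset\Omega$ and consider only points of $B_{1/4}$. Constants may depend on $u$, $f$ and $F$, but not on $k$. Put $r_k=2^{-k}$. Mollifying $f$ at the scale $r_k$, we get functions $f_k$ with
$$|f-f_k|\leq Cr_k^\alpha,\qquad|\nabla f_k|\leq Cr_k^{\alpha-1}\qquad\text{in }\bar B_1.$$
Let $u_k$ solve $F(D^2u_k)=f_k$ in $B_1$ with $u_k=u$ on $\partial B_1$. By Theorem \ref{basic},
$$u-u_k\in S(Cr_k^\alpha),\qquad|u-u_k|\leq Cr_k^\alpha,\qquad\sup_{B_{3/4}}|\nabla u_k|\leq C.$$
The same theorem, applied to $u_k$ and its translates, shows that the difference quotients of $u_k$ belong to $S(Cr_k^{\alpha-1})$ in $B_{3/4}$. Hence so do the derivatives $\partial_iu_k$.

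Apply Theorem \ref{lin} to $u-u_k$ and to each $\partial_iu_k$, with $t=r_k^{\gamma-\alpha}$. We obtain a set $E_k\subset B_{1/2}$ with $|E_k|\leq Cr_k^{\eps_0(\alpha-\gamma)}$, such that for $x\in B_{1/2}\setminus E_k$ there are affine functions $\ell,\ell_1,\dots,\ell_n$ satisfying
$$|(u-u_k-\ell)(y)|\leq Cr_k^\gamma|y-x|^2,\qquad|(\partial_iu_k-\ell_i)(y)|\leq Cr_k^{\gamma-1}|y-x|^2$$
in $B_{3/4}$. Integrating the second inequality along segments starting at $x$, we find a polynomial $q$ of degree at most two with
\begin{equation}\label{approx}
|u(y)-q(y)|\leq Cr_k^\gamma|y-x|^2+Cr_k^{\gamma-1}|y-x|^3\qquad\text{in }B_{3/4}.
\end{equation}

Call a dyadic cube of side $r_k$ {\it bad} if it is contained in $E_k$. There are at most $Cr_k^{-n+\eps_0(\alpha-\gamma)}$ bad cubes of this size. Consequently the set of points lying in infinitely many bad cubes has $s$-dimensional Hausdorff measure zero for every $s>n-\eps_0(\alpha-\gamma)$.

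Let $x_0\in B_{1/4}$ lie outside this set. For all large $k$ the cube of side $r_k$ containing $x_0$ also contains a point $x\in B_{1/2}\setminus E_k$. By \eqref{approx} there are polynomials $q_k$ of degree at most two with
$$\sup_{B(x_0,r_k)}|u-q_k|\leq Cr_k^{2+\gamma}.$$
It follows that $|D^j(q_k-q_{k+1})(x_0)|\leq Cr_k^{2+\gamma-j}$ for $j=0,1,2$. These bounds are summable in $k$. So $q_k$ converges to a polynomial $q_\infty$, and $|q_k-q_\infty|\leq Cr_k^{2+\gamma}$ in $B(x_0,r_k)$. Choosing $k$ with $r_{k+1}\leq|y-x_0|<r_k$, we get $|u(y)-q_\infty(y)|\leq C|y-x_0|^{2+\gamma}$ for $y$ near $x_0$. Thus $u$ is $\C^{2,\gamma}$ at $x_0$. \qed

\end{document}
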